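\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\N}{{\bf N}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Oi}{{\mathcal O}_\infty}
\newcommand{\dn}{\dim_{\rm nuc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{The nuclear dimension of higher rank graph $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $C^*$--algebra of a row finite $k$-graph with no sources has finite nuclear dimension, with a bound depending only on $k$. When there are finitely many vertices the nuclear dimension is at most $k$, which is best possible. It follows that the $C^*$--algebra of any directed graph has nuclear dimension at most one.
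\end{abstract}

\maketitle
\tableofcontents

\noindent
Kumjian and Pask proved that the $C^*$--algebra of a row finite $k$-graph $\Lambda$ with no sources is nuclear and lies in the bootstrap class, so that it is classifiable when it is simple and purely infinite \cite[Theorem 5.5]{kp}. In this paper we strengthen nuclearity to finite nuclear dimension in the sense of \cite{wz2}. With no further hypothesis on $\Lambda$ we prove (Theorem \ref{main}) that
\begin{equation}\label{general}
\dn C^*(\Lambda)\le \binom{k+3}{3}+2k-1 .
\end{equation}
If $\Lambda^0$ is finite, that is, if $C^*(\Lambda)$ is unital, we prove (Theorem \ref{sharp}) that
\begin{equation}\label{best}
\dn C^*(\Lambda)\le k .
\end{equation}
This is optimal, since $C(\T^k)$ is a $k$-graph algebra. For $k=1$ the finiteness assumption can be dropped (Corollary \ref{graphs}), which answers \cite[Problem LXXXIII]{stw}. We have not been able to prove (\ref{best}) when $k\ge2$ and $\Lambda^0$ is infinite.

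The closest earlier work is that of Evington, Faurot and Schafhauser \cite{efs}. They obtain the bound $2$ for all directed graphs, and the bound $1$ when no path leads from an isolated cycle to another cycle; they also report a weaker bound for directed graphs due to J.~Wu and V.~Wu. For $k\ge2$ the results known to us concern special classes. The $2$-graph algebras of \cite{rss} are Kirchberg algebras, and Pask \cite{p} treats purely infinite algebras of topological dimension zero by means of \cite{bgsw}. Hirshberg and Wu \cite{hw} bound the nuclear dimension of crossed products by arbitrary actions of $\Z^k$, and of more general groups, on finite dimensional spaces. Their result corresponds to the case in which the shift maps are invertible.

The paper is arranged as follows. The first section fixes notation. In the second we sort infinite paths by the rank of their group of short periods, and show how to extend approximations from a set of periodic paths to a neighbourhood of it. This plan is taken from \cite{hw}. The third section contains two combinatorial lemmas. One is a marker construction in the manner of Gao and Jackson \cite{gj}, run after the colour reduction of Cole and Vishkin \cite{cv}; local algorithms are applied to commuting maps in a similar way in \cite{swy}. The other is a continuous form of a majority colouring argument from \cite{kos}.

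The fourth section deals with the main difficulty. In an infinite $k$-graph the number of paths of length $n$ may grow so quickly that the marker construction cannot be run everywhere. We arrange that it fails only on a very small set, and that the part of the algebra over this set factors through an $\Oi$-stable algebra. Treating a small remainder in this way goes back to \cite{tw}, and our formula for the isometries is an averaging device of the kind used in \cite{sz}. Where the markers exist we use a partition of unity, as in \cite{gwy}. In the fifth section we prove (\ref{general}) and draw some consequences.

In \S 6 we prove (\ref{best}). As in \cite{efs}, which develops an idea of Brake and Winter \cite{bw}, we use induction on gauge--invariant ideals and absorb the transition between an ideal and its quotient into one colour. The new step is a rotation, reminiscent of Berg's technique, which removes the extra colour needed in \cite{efs}.

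Throughout, $k\ge1$, $p=(1,\dots,1)\in\N^k$, and $k$-graphs are row finite with no sources. We use the notation of \cite{kp}; in particular $\alpha$ denotes the gauge action. We abbreviate ``completely positive and contractive'' to c.p.c.

\section{Groupoids and coloured approximations}

\noindent
Let $X$ be a second countable, locally compact, totally disconnected Hausdorff space, and let $\sigma$ be an action of $\N^k$ on $X$ by local homeomorphisms. Put
\[
G=\{(x,m-n,y): m,n\in\N^k,\ \sigma^mx=\sigma^ny\}.
\]
We call $x,y$ the {\bf ends} of $(x,d,y)$ and $d$ its {\bf degree}. For fixed $m,n$ the triples $(x,m-n,y)$ with $\sigma^mx=\sigma^ny$ form an open subset of $G$, whose topology is inherited from $X\times X$. The groupoid $G$ is \'etale and amenable \cite[Lemma 3.5]{sw}. Hence its locally closed \'etale subgroupoids are amenable, and we need not distinguish full from reduced $C^*$--algebras. For $X=\Lambda^\infty$ we have $C^*(G)\cong C^*(\Lambda)$ by \cite[Corollary 3.5]{kp}.

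Until the end of \S 5 we fix a compact open set $X_0\subseteq X$ and write $\Gamma=G|_{X_0}$ and $B=C^*(\Gamma)$. For $N\in\N$ the set
\[
\Gamma_N=\{(x,m-n,y)\in\Gamma:\sigma^mx=\sigma^ny,\ m,n\le Np\}
\]
is compact and open, and $\Gamma_M\Gamma_N\subseteq\Gamma_{M+N}$. A function on a subset $Y$ of $X_0$ is {\bf $N$-flat} if its values at the two ends of each element of $\Gamma_N|_Y$ differ by at most $1/N$. On $C_c(\Gamma_s)$ the $C^*$--norm is equivalent to the supremum norm. So a given element of $B$ almost commutes with all sufficiently flat continuous functions with values in $[0,1]$.

\begin{dfn}
A map $\theta:A\to D$ between $C^*$--algebras is {\bf $n$-coloured within $\ep$ on $\F\subseteq A$} if there are finite dimensional $C^*$--algebras $F_1,\dots,F_n$, c.p.c.\ maps $\psi_i:A\to F_i$ and c.p.c.\ order zero maps $\phi_i:F_i\to D$ such that $\|\theta(a)-\sum_i\phi_i\psi_i(a)\|<\ep$ for $a\in\F$. It is {\bf $n$-coloured} if this holds for all finite $\F$ and all $\ep>0$. Thus $\dn A\le n-1$ means that ${\rm id}_A$ is $n$-coloured.
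\end{dfn}

\noindent
We shall use the following facts.
\begin{itemize}
\item[(N1)] Nuclear dimension does not increase on passing to quotients, hereditary subalgebras or inductive limits; it is a Morita invariant; and $\dn C(\T^l)=l$ \cite{wz2}. An $n$-coloured homomorphism remains $n$-coloured as a map into any hereditary subalgebra containing its image \cite[Proposition 1.6]{bgsw}.
\item[(N2)] The c.p.c.\ order zero maps on $A$ correspond to the homomorphisms on $C_0(0,1]\otimes A$ \cite{wz1}. When $A$ is finite dimensional they lift along quotient maps (see \cite[\S1]{wz2}).
\item[(N3)] If $D$ is separable and nuclear then $\dn(D\otimes\Oi)\le1$ \cite{bgsw}. The proof given there shows that $d\mapsto d\otimes y$ is $1$-coloured whenever $y\in\Oi$ is positive with spectrum $[0,1]$.
\end{itemize}

\section{Periodic points}

\noindent
Let $P_l(N)$ be the set of $x\in X_0$ for which $\{d:(x,d,x)\in\Gamma_N\}$ spans a subspace of dimension at least $l$. For a subgroup $H\le\Z^k$ and $t\in\N$ put
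\[
Y_H(t)=\{x\in X_0:\sigma^mx=\sigma^nx\text{ whenever }m,n\ge tp\text{ and }m-n\in H\}.
\]

\begin{lem}\label{periodic}
\begin{itemize}
\item[(i)] $Y_H(t)$ is compact, and it is relatively open in $Y_H(t')$ for $t'\ge t$.
\item[(ii)] If an element of $\Gamma_s$ has one end in $Y_H(t)$, then its other end is in $Y_H(t+s)$.
\item[(iii)] Given $l$ and $N$, there are $t$ and finitely many subgroups $H_i$ of rank $l$, with distinct spans, such that $P_l(N)\subseteq\bigcup_iY_{H_i}(t)$.
\item[(iv)] If $Z$ is relatively clopen in $Y_H(t)$, then $\Gamma|_Z\cup\Gamma|_{X_0\setminus Z}$ is an open subgroupoid of $\Gamma$. In particular $\Gamma|_Z$ is \'etale.
\end{itemize}
\end{lem}

\begin{proof}
By Gordan's lemma the monoid $\{(m,n)\in\N^{2k}:m-n\in H\}$ is finitely generated. So $Y_H(t)$ is defined by finitely many equations $\sigma^{tp+m}x=\sigma^{tp+n}x$. At a point of $Y_H(t')$ near $Y_H(t)$, the two sides of such an equation are close together and are identified by the locally injective map $\sigma^{(t'-t)p}$. Hence they are equal, which proves (i). Part (ii) is immediate.

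For (iii), only finitely many $l$-dimensional subspaces are spanned by subsets of $[-N,N]^k\cap\Z^k$. For each of them let $H_i$ be the intersection of the groups generated by those subsets which span it. Each $x\in P_l(N)$ has some $H_i$ in its isotropy group, and any given element of $H_i$ is realised at $x$ in $\Gamma_t$ with $t$ independent of $x$. Apply this to the differences $m-n$ in the finitely many equations above.

By (i) and (ii), the elements of $\Gamma_s$ with exactly one end in $Z$ form a closed set for each $s$. This gives (iv).
\end{proof}

\noindent
Write $D_\infty=\ell^\infty(D)/c_0(D)$. For $Y=Y_H(t)$, restriction of functions extends to a c.p.c.\ map $a\mapsto a|_Y$ from $B$ to $C^*(\Gamma|_Y)$, because it is a compression in each regular representation.

\begin{lem}\label{extend}
Given $H$, $t_0$ and $M\ge1$, put $t=t_0+2M^2$ and $Y=Y_H(t)$. There are locally constant functions $\chi:Y\to[0,1]$ and $\chi_n:X_0\to[0,1]$, and a c.p.c.\ order zero map $\rho:C^*(\Gamma|_Y)\to B_\infty$, such that:
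\begin{itemize}
\item[(i)] each $\chi_n$ is $M$-flat and equals $1$ on $Y_H(t_0)$, and every neighbourhood of $Y$ contains $\supp\chi_n$ for large $n$;
\item[(ii)] $\rho(\chi\,a|_Y\,\chi)=(\chi_na\chi_n)_n$ for $a\in C_c(\Gamma_M)$;
\item[(iii)] $\rho(C^*(\Gamma|_{W\cap Y}))\subseteq(1_WB1_W)_\infty$ for every clopen $W\subseteq X_0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $t(x)$ be the least $t'$ with $x\in Y_H(t')$, or $\infty$ if there is none, and put $\chi(x)=\min\{1,(t-t(x))_+/2M^2\}$. By \ref{periodic}, $\chi$ is locally constant on $Y'=Y_H(t+M)$ and changes by at most $1/2M$ along $\Gamma_M$. Choose a clopen set $U$ with $U\cap Y'=Y$, and a locally constant $\chi':X_0\to[0,1]$ supported in $U$ which agrees with $\chi$ on $Y'$. The open subgroupoid ${\mathcal H}=\Gamma|_Y\cup\Gamma|_{X_0\setminus Y}$ contains $\Gamma_M|_U$, and
\[
0\to C^*(\Gamma|_{X_0\setminus Y})\to C^*({\mathcal H})\to C^*(\Gamma|_Y)\to0
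\]
is exact. Taking convex combinations of characteristic functions, we get a quasicentral approximate identity $(1-g_n)$ for the ideal in which the $g_n$ are locally constant, equal to $1$ on $Y$, and have supports shrinking to $Y$. Then $\rho(b|_Y)=(g_nbg_n)_n$, for $b\in C^*({\mathcal H})$, defines a c.p.c.\ order zero map. Put $\chi_n=g_n\chi'$. Then (ii) and (iii) hold.

It remains to check flatness. The elements of $\Gamma_M$ along which $\chi'$ changes by more than $1/2M$ form a compact set with no ends in $Y$. For large $n$, $\chi_n$ vanishes at their ends. Along any other element of $\Gamma_M|_U$ the change in $g_n$ tends to $0$ uniformly, by quasicentrality. For any other element of $\Gamma_M$ with an end outside $U$ we have $\chi'\le1/2M$ at both ends. So (i) holds once finitely many terms are discarded.
\end{proof}

\noindent
Now fix $H$ of rank $l$ and $Y=Y_H(t)$. Let $\bar H$ be the set of integer points in the span of $H$, and put $\Phi=\bar H/H$, a finite group. Choose a decomposition $\Z^k=\bar H\oplus L$ and identify $L$ with $\Z^r$, where $r=k-l$. Then $\Z^k/H=\Phi\times L$. We write $\bar d$ for the $L$-component of an element $d$ of either group.

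For $x\in Y$ and $n\ge tp$, the point $\sigma^nx$ depends only on the class of $n$ modulo $H$. So if $Z\subseteq Y$ is relatively clopen, $F\subseteq L$ is finite and $u$ is large, we may define
\begin{equation}\label{tau}
\tau:Z\times(\Phi\times F)\to X^\Phi,\qquad \tau(x,g)=(\sigma^{up+g+\varphi}x)_{\varphi\in\Phi}.
\end{equation}
Let $\Omega$ be the image of $\tau$. The group $\Phi$ acts on $X^\Phi$ by translating coordinates. This action commutes with the coordinatewise action of $\sigma$, and $\tau(x,g+\varphi)=\varphi\tau(x,g)$. Given $s$, for large $u$ we also have
\begin{equation}\label{move}
\tau(x,g+d)=\tau(y,g)\qquad\text{if }(x,d,y)\in\Gamma_s|_Z\text{ and }g,\,g+d\in\Phi\times F.
\end{equation}

\begin{lem}\label{cover}
The maps $\tau$ and $\sigma^n|_\Omega$, for $n\in\N^k$, are finite covering maps onto their images.
\end{lem}

\begin{proof}
Fix representatives in $\Z^k$ for $g$ and $g'$. The equation $\sigma^n\tau(x,g)=\sigma^n\tau(y,g')$ says that $(x,g-g',y)$ lies in a certain open subset of the \'etale groupoid $\Gamma|_Z$. So $\sigma^n\tau$ is open onto its image. It is also locally injective and has compact domain, so it is a finite covering map. The case $n=0$ gives the claim for $\tau$, and the claim for $\sigma^n|_\Omega$ follows.
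\end{proof}

\begin{lem}\label{model}
Let $Z\subseteq Y$ be relatively clopen and let $b:Z\to L$ be locally constant. Then ${\mathcal L}=\{(x,d,y)\in\Gamma|_Z:\bar d=b(x)-b(y)\}$ is an open subgroupoid of $\Gamma|_Z$, and $\dn C^*({\mathcal L})\le l$.
\end{lem}

\begin{proof}
The first claim is clear. For large $u$ put $\tau_u(x)=\tau(x,b(x))$, using (\ref{tau}) with $F=b(Z)$. By \ref{cover}, $\tau_u:Z\to\Omega$ is a local homeomorphism. The sets
\[
{\mathcal L}_u=\{(x,\,d_0+b(x)-b(y),\,y): d_0\in\bar H,\ d_0\tau_u(x)=\tau_u(y)\}
\]
are open subgroupoids which increase to ${\mathcal L}$. Each is the pullback along $\tau_u$ of the transformation groupoid of $\bar H$ acting, through $\Phi$, on $\Omega'=\Phi\tau_u(Z)$. So $C^*({\mathcal L}_u)$ is Morita equivalent to $C(\Omega')\rtimes\bar H$. Since $\Omega'$ is an inverse limit of finite $\Phi$-sets, this crossed product is an inductive limit of finite direct sums of matrix algebras over $C(\T^l)$. Now apply (N1).
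\end{proof}

\section{Two colouring lemmas}

\noindent
The first lemma builds a partition of unity from a finite window of a colouring of $\Z^r$. It is important that the number of colours may be very large compared with the window. We use the supremum norm on $\Z^r$.

\begin{lem}\label{rule}
Let $r,s\ge1$ and $\delta>0$. If $T$ is large enough and $C$ is a set with $\log_2|C|\le T^{2r+1}$, then to each injection $\pi:[-T,T]^r\cap\Z^r\to C$ one can assign $f_i(\pi)\in[0,1]$ and $b_i(\pi)\in\Z^r$, for $0\le i\le r$, with $\sum_if_i(\pi)^2=1$ and with the following property. If $|d|\le s$ and $\pi'(g+d)=\pi(g)$ whenever both sides are defined, then $|f_i(\pi')-f_i(\pi)|\le\delta$; and if moreover $f_i(\pi')f_i(\pi)\ne0$, then $b_i(\pi')-b_i(\pi)=d$.
\end{lem}

\begin{proof}
Take $w$ large in terms of $r,s,\delta$, and put $D=4r\cdot21^r(8w+1)+1$. Call a colouring of $\Z^r$ proper if distinct points within distance $10D$ have distinct colours. After enlarging $C$ if necessary, each $\pi$ extends to a proper colouring. We shall define functions $f_i,b_i$ on $\Z^r$ from a proper colouring by a translation equivariant rule which reads only a window of radius $T/2$. We then evaluate them at $0$.

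Write the colours as binary strings of equal length. Recolour each point $g$ by recording, for every $e$ with $0<|e|\le10D$, the first place where the strings at $g$ and $g+e$ differ, together with the digit of $g$ in that place. The new colouring is proper, since $g$ and $g+e$ have different records at $e$. It has at most $(2\lceil\log_2|C|\rceil)^{(20D+1)^r}$ colours. After doing this twice, the number of colours is bounded by a power of $\log T$.

Now go through these colours in order. A point of the current colour becomes a marker if there is no earlier marker within distance $D$. Each new marker receives a cube centred on it, of radius between $D$ and $2D$. We take the least radius for which each face hyperplane is more than $4w$ away from all parallel face hyperplanes of earlier markers within distance $10D$. There are at most $21^r$ such markers, so fewer than $D$ radii are excluded. The cubes cover $\Z^r$. Assign each point to the marker of least colour whose cube contains it. A ball of radius $w$ is cut by at most one cube in each coordinate direction, so its points are assigned to at most $r+1$ markers.

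For a marker $m$, let $\lambda_m(g)$ be the proportion of the ball of radius $w$ about $g$ which is assigned to $m$. It changes by at most $\eta=rs/w$ when $g$ moves by at most $s$. List these values in decreasing order as $\lambda^0\ge\dots\ge\lambda^r\ge\lambda^{r+1}=0$, and put
\[
\mu_i=(\lambda^i-\lambda^{i+1}-2\eta)_+,\qquad f_i=\Big(\mu_i\Big/\sum_j\mu_j\Big)^{1/2}.
\]
For large $w$ we have $\sum_j\mu_j\ge1/(2r+2)$, and $f_i$ changes by at most $\delta$ when $g$ moves by at most $s$. If $\mu_i(g)>0$, then the set of $i+1$ markers with the largest values is well defined, and it is the same at all points within distance $s$ of $g$. Let $b_i(g)$ be the position, relative to $g$, of the lexicographically first of them; put $b_i(g)=0$ if $\mu_i(g)=0$. The radius read by the whole construction is bounded by a power of $\log T$, so it is at most $T/2$ for large $T$.
\end{proof}

\begin{lem}\label{majority}
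Let $W$ be a compact totally disconnected metrisable space and let $W_0\subseteq W$ be closed. For $z\in W_0$ let $\mu_z$ be a positive measure on $W$ of mass at most $M$, and suppose that $z\mapsto\mu_z(U)$ is locally constant for every clopen $U$. Suppose also that $W$ has a clopen partition $U_1,\dots,U_m$ with $\mu_z(U_i)=0$ for $z\in U_i\cap W_0$. Then for each $q$ there is a locally constant $\kappa:W\to\{1,\dots,q\}^2$ such that $\mu_z(\kappa^{-1}(\kappa(z)))\le2M/q$ for all $z\in W_0$.
\end{lem}

\begin{proof}
Define $\kappa'$ on $U_1,\dots,U_m$ in turn. At $z\in U_i\cap W_0$ choose the least colour in $\{1,\dots,q\}$ among those having the smallest $\mu_z$-measure in $U_1\cup\dots\cup U_{i-1}$. This choice is locally constant; extend it to a locally constant function on $U_i$. Define $\kappa''$ in the same way using the reverse order, and take $\kappa=(\kappa',\kappa'')$.
\end{proof}

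\section{The aperiodic directions}

\noindent
We keep the notation $H,l,r,Y,\Phi,L$ of \S2. A set $Z\subseteq Y$ is {\bf $N$-aperiodic} if $d\in\bar H$ whenever $x\in Z$ and $(x,d,x)\in\Gamma_N$.

\begin{prop}\label{decompose}
Suppose $r\ge1$, and let $s,m\ge1$ and $\delta>0$. There is $N$ with the following property. For every $N$-aperiodic relatively clopen $Z\subseteq Y$ and all contractions $a_1,\dots,a_m\in C_c(\Gamma_s|_Z)$, there are locally constant functions $h,e_0,\dots,e_r:Z\to[0,1]$ and $b_0,\dots,b_r:Z\to L$, and contractions $v_1,v_2\in C^*(\Gamma|_Z)$, such that:
\begin{itemize}
\item[(i)] $h+\sum_ie_i^2=1$, and $h$ and the $e_i$ change by at most $\delta$ along $\Gamma_s|_Z$;
\item[(ii)] $\bar d=b_i(x)-b_i(y)$ whenever $(x,d,y)\in\Gamma_s$ and $x,y\in\supp e_i$;
\item[(iii)] $v_i^*v_jh=\delta_{ij}h$, $\|[v_i,h]\|\le\delta$ and $\|[v_i,a_j]\|\le\delta$.
\end{itemize}
\end{prop}

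\begin{proof}
After a small perturbation we may assume that the $a_j$ are locally constant, with values in a finite set which is independent of $Z$ and of the original $a_j$. Fix a large integer $n$ and a large cube $F\subseteq L$ centred at $0$; how large they must be is determined in Steps 4 and 5 and depends only on $s$, $\delta$ and the decomposition of $\Z^k$. Fix $u$ so that (\ref{tau}) and (\ref{move}) apply. A further parameter $T$ is chosen in Step 2, and $N$ is chosen last. We call a quantity {\em bounded} if it has a bound independent of $T$, $N$, $Z$ and the $a_j$.

\medskip\noindent{\em Step 1: types and pools.}
There is $u'$ such that $\tau(x,g)=\tau(y,g)$ implies $\sigma^{u'p}x=\sigma^{u'p}y$. Fix a locally constant function $\iota$ on $X_0$ such that $\sigma^{u'p}$ is injective on its level sets. Then $(x,g)\mapsto(\iota(x),g)$ is injective on each fibre of $\tau$, so these fibres have bounded size.

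Write $\omega\to_d\omega'$ if $\bar d\ne0$ and $\omega=\tau(x,g)$, $\omega'=\tau(x,g+d)$ for some $x$ and $g$. In that case call $\omega$ and $\omega'$ {\em adjacent}. This defines a closed graph on $\Omega$ whose degree is at most a bounded number $\Delta\ge1$, and in which the neighbours of a clopen set form a clopen set. Adjacency depends only on $\Phi$-orbits. For large $N$, aperiodicity shows that the induced graph on $\Omega/\Phi$ has no loops. Partition $\Omega/\Phi$ into independent clopen sets and colour them greedily. This gives a $\Phi$-invariant locally constant function $j:\Omega\to\{0,\dots,\Delta\}$ which takes different values at adjacent points.

Put $T_i=T+(n-i)\operatorname{diam}F$ for $0\le i\le n$. Choose $u_1$ and $N_0$ with $0\le u_1p+g\le N_0p$ for all $g\in L$ with $|g|\le T_0$. Put $N_j=N_0+jD$, where $D\in\N$ satisfies $Dp+g\ge0$ for all $g\in F-F$.

We claim that $\Omega$ has a partition into a bounded number of clopen sets, called {\em types} and permuted by $\Phi$, such that whenever $\omega$ and $\omega'$ have the same type:
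\begin{itemize}
\item[(a)] $j(\omega)=j(\omega')$;
\item[(b)] there is a bijection $(x,g)\mapsto(x',g)$ from $\tau^{-1}(\omega)$ to $\tau^{-1}(\omega')$ with $\iota(x')=\iota(x)$, and $a_i(x,d,y)=a_i(x',d,y')$ for all $i$ whenever $d\in[-s,s]^k$ and $(x,g+d),(y,g)\in\tau^{-1}(\omega)$;
\item[(c)] if $\omega'\in\Phi\omega$ and $\sigma^{N_\Delta p}\omega'=\sigma^{N_\Delta p}\omega$, then $\omega'=\omega$.
\end{itemize}
Indeed, the data in (a) and (b) are locally constant by \ref{cover}, and take a bounded number of values. For (c), take a clopen partition of $\Omega$, permuted by $\Phi$, such that $\sigma^{N_\Delta p}$ is injective on each cell. Label the cells by an equivariant map into $\bigsqcup_{\Phi'\le\Phi}\Phi/\Phi'$ which is injective on each orbit of cells. Points with the same label satisfy (c). Now take the common refinement of all $\Phi$-translates of the partition given by these data and labels.

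Two points $\omega,\omega'$ lie in the same {\em pool} if they have the same type and the same image under $\sigma^{N_{j(\omega)}p}$. The pools are finite and are permuted by $\Phi$. The pairs of distinct points in a common pool form a compact set, and by (c) no such pair lies in a single $\Phi$-orbit. So there is a $\Phi$-invariant locally constant function $\Omega\to\N$ which is injective on each pool. We use it to order the pools. By \ref{cover}, anything defined from locally constant data by counting and ordering within pools is again locally constant.

\medskip\noindent{\em Step 2: levels.}
For $g\in L$ with $|g|\le T_0$, let $\xi_g(\omega)\in X^\Phi/\Phi$ be the orbit of $\sigma^{u_1p+g}\omega$. Whenever both sides are defined,
\begin{equation}\label{window}
\xi_g(\tau(x,g'))=\xi_{g+\bar g'}(\tau(x,0)).
\end{equation}
For large $N$, aperiodicity gives $\xi_g(\omega)\ne\xi_{g'}(\omega)$ whenever $g\ne g'$. Let $W=\bigcup_g\xi_g(\Omega)$, and let $\eta>0$ be the constant specified in Step 3, which does not depend on $T$.

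We construct locally constant colourings $\kappa_1,\dots,\kappa_n$ of $W$. Given $\kappa_1,\dots,\kappa_i$, let $\Omega_i$ be the set of $\omega$ for which each of these colourings takes some value twice on $\{\xi_g(\omega):|g|\le T_i\}$. In particular $\Omega_0=\Omega$. The $\Omega_i$ are decreasing, clopen and $\Phi$-invariant. We shall arrange that
\begin{equation}\label{small}
|P\cap\Omega_{i+1}|\le\eta\,|P\cap\Omega_i|\qquad\text{for every pool }P\text{ and every }i<n.
\end{equation}

Let $E$ be the intersection of $\Omega_i$ with a type, and let $g\ne g'$ have norm at most $T_0$. For $z\in W_0=\xi_g(\Omega)$, consider the nonempty fibres of $\sigma^{u_1p+g}|_E$ over the points of the orbit $z$. Let $\mu_z$ be the sum of the images under $\xi_{g'}$ of the uniform probability measures on these fibres. Its mass is at most $|\Phi|$, and by \ref{cover} the function $z\mapsto\mu_z(U)$ is locally constant for clopen $U$. By compactness, some clopen partition of $W$ separates $\xi_g(\omega)$ from $\xi_{g'}(\omega)$ for every $\omega$. So Lemma \ref{majority} gives a colouring with $q^2$ colours for which, in each fibre, the proportion of $\omega$ with $\xi_g(\omega)$ and $\xi_{g'}(\omega)$ of the same colour is at most $2|\Phi|/q$. For each pool $P$ of this type, $P\cap\Omega_i$ is a union of such fibres.

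Take $q=\lceil2|\Phi|(2T_0+1)^{2r}/\eta\rceil$, and let $\kappa_{i+1}$ be the product of these colourings over all types and all pairs $g,g'$. Then (\ref{small}) holds. The logarithm of the number of colours of $\kappa=(\kappa_1,\dots,\kappa_n)$ is $O(T^{2r}\log T)$. We may therefore fix $T$ so that Lemma \ref{rule} applies to these colours, with tolerance $\delta/2$ and for all shifts $\bar d$ with $d\in[-s,s]^k$. Then we fix $N$.

The {\em level} of $\omega$ is the largest $i$ with $\omega\in\Omega_i$. By (\ref{window}) and the choice of the $T_i$, the levels of $\tau(x,g)$ and $\tau(x,g')$ differ by at most $1$.

\medskip\noindent{\em Step 3: a matching.}
Define the {\em class} of $\omega$ by downward induction on $j(\omega)$. It consists of the type of $\omega$, its level, and the set of pairs $(d,\text{class of }\omega')$ for which $\omega\to_d\omega'$ and $j(\omega')>j(\omega)$. The classes are clopen and are permuted by $\Phi$. Their number is at most a bounded number $S$, which does not depend on $\eta$. We take $\eta=(1+4\Delta^2S)^{-1}$.

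A {\em subpool} is the intersection of a pool with a class. If $\omega\to_d\omega'$ and $j(\omega')>j(\omega)$, then by the choice of $D$ the point $\sigma^{N_{j(\omega')}p}\omega'$ is determined by $d$ and $\sigma^{N_{j(\omega)}p}\omega$. Consequently, if $Q'$ and $Q$ are subpools with $j(Q')<j(Q)$, and one point of $Q'$ is adjacent to a point of $Q$, then every point of $Q'$ is.

Go through the values of $j$ in increasing order. In each subpool $Q$ select the first $\lfloor|Q|/2\Delta^2\rfloor$ points which are not adjacent to a point already selected. There are enough such points. Indeed, the earlier subpools adjacent to $Q$ consist of neighbours of $Q$, so their total size is at most $\Delta|Q|$. They contain at most $|Q|/2\Delta$ selected points, which exclude at most half of $Q$. The selected points form a clopen $\Phi$-invariant set $A$, no two points of which are adjacent.

Let $P$ be a pool and let $1\le i\le n$. By (\ref{small}), $P$ has at least $4\Delta^2S|P\cap\Omega_i|$ points of level $i-1$. Considering the largest subpool among them, we see that at least $2|P\cap\Omega_i|$ of these points lie in $A$. Let $\beta^1$ and $\beta^2$ send the $c$th point of level $i$ in $P$ to the $(2c-1)$th and $2c$th points of level $i-1$ in $P\cap A$. Then $\beta^1,\beta^2$ are $\Phi$-equivariant homeomorphisms from $\Omega_1$ onto disjoint clopen subsets of $A$. They preserve pools and lower the level by $1$.

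\medskip\noindent{\em Step 4: the isometries.}
If $\tau(x,g)\in\Omega_1$, use (b) to define $\beta^i_g(x)=x'$ by the conditions $\tau(x',g)=\beta^i\tau(x,g)$ and $\iota(x')=\iota(x)$. By equivariance, $\beta^i_g$ depends only on $\bar g$. Since $\beta^i$ preserves pools, the triples $(\beta^i_g(x),0,x)$ form a compact open bisection of $\Gamma|_Z$. Let $w^i_g$ be its characteristic function. The partial isometries $w^i_g$, for $i=1,2$ and $g\in F$, have mutually orthogonal ranges. For distinct $g$ this is because $A$ contains no adjacent points, and for equal $g$ it is because $\beta^1,\beta^2$ have disjoint images. Hence
\[
v_i=|F|^{-1/2}\sum_{g\in F}w^i_g
\]
is a contraction. Let $\nu(x)$ be the level of $\tau(x,0)$, and put $h=(\nu-1)_+/(n-1)$. If $h(x)>0$ then $\tau(x,g)\in\Omega_1$ for every $g$, so $v_i^*v_jh=\delta_{ij}h$. Each $\beta^i_g$ changes $\nu$ by at most $3$, so orthogonality of the ranges gives $\|[v_i,h]\|\le3/(n-1)$.

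Let $a$ be the homogeneous part of degree $d\in[-s,s]^k$ of one of the $a_j$; it is a contraction. By (\ref{move}) and (b) we have $aw^i_g=w^i_{g+\bar d}\,a$ whenever $g,g+\bar d\in F$. Only the remaining terms contribute to $[v_i,a]$, and so
\[
\|[v_i,a]\|\le2\big(|F\setminus(F-\bar d)|/|F|\big)^{1/2}.
\]
Summing over $d$, we obtain (iii) when $n$ and $F$ are large.

\medskip\noindent{\em Step 5: the partition of unity.}
If $\nu(x)<n$, then $\pi_x(g)=\kappa(\xi_g(\tau(x,0)))$ is injective on $\{|g|\le T\}$. In the notation of \ref{rule}, put $e_i(x)=(1-h(x))^{1/2}f_i(\pi_x)$ and $b_i(x)=b_i(\pi_x)$. If $\nu(x)=n$, so that $h(x)=1$, put $e_i(x)=0$ and $b_i(x)=0$. We may assume that $F$ contains $\bar d$ for all $d\in[-s,s]^k$. For $(x,d,y)\in\Gamma_s|_Z$ we then have $\tau(x,d)=\tau(y,0)$. Thus $|\nu(x)-\nu(y)|\le1$, and by (\ref{window}) $\pi_x(g+\bar d)=\pi_y(g)$ where both are defined. Lemma \ref{rule} now gives (ii), and it gives (i) once $(n-1)^{-1/2}\le\delta/2$.
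\end{proof}

\noindent
Put $m_l=(l+1)(k-l+1)+2$ for $l<k$, and $m_k=k+1$.

\begin{prop}\label{stratum}
Let $\F\subseteq C^*(\Gamma|_Y)$ be finite and let $\ep>0$. There is $N$ such that, for every locally constant $N$-flat function $f:Y\to[0,1]$ whose support $Z$ is $N$-aperiodic, the map $a\mapsto faf$ from $C^*(\Gamma|_Y)$ to $C^*(\Gamma|_Z)$ is $m_l$-coloured within $\ep$ on $\F$.
\end{prop}

\begin{proof}
If $l=k$ this follows from \ref{model} with $b=0$. Let $l<k$, and assume, as we may, that $\F\subseteq C_c(\Gamma|_Y)$. Suppose that the conclusion fails for a sequence $f_N$ with supports $Z_N$. Apply \ref{decompose} to the elements $f_Naf_N$, where $a$ runs through initial segments of a sequence in $C_c(\Gamma|_Y)$ which is dense in the unit ball. In doing so let $s,m\to\infty$ and $\delta\to0$ slowly enough. We obtain elements $h,e_i,v_i$ of
\[
E=\prod_NC^*(\Gamma|_{Z_N})\Big/\bigoplus_NC^*(\Gamma|_{Z_N})
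\]
which commute with the range of the order zero map $\theta(a)=(f_Naf_N)_N$. Hence
\[
\theta(a)=h\theta(a)+\sum_{i=0}^re_i\theta(a)e_i .
\]
By \ref{decompose}(ii), for $a\in\F$ and large $N$ the $N$th term of $e_i\theta(a)e_i$ lies in a subalgebra of the kind considered in \ref{model}. By Arveson's extension theorem, each of these $r+1$ summands therefore needs at most $l+1$ colours.

The map $a\mapsto h\theta(a)$ is c.p.c.\ of order zero, so by (N2) its range generates a separable nuclear $C^*$--algebra $D$. The algebra $C=C^*(1,v_1,v_2)$ commutes with $D$. In the quotient of $C$ by the annihilator of $D$, the $v_i$ are isometries with orthogonal ranges. If $D\ne0$ this quotient therefore contains $\Oi$ unitally. So multiplication defines a homomorphism $D\otimes\Oi\to E$ with $d\otimes1\mapsto d$. By (N3), the map $a\mapsto h\theta(a)$ is $2$-coloured. Lifting the order zero maps by (N2), we see that the conclusion holds for $f_N$ when $N$ is large, which is a contradiction.
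\end{proof}

\section{Finite nuclear dimension}

\begin{thm}\label{main}
Let $G$ be the groupoid of an action of $\N^k$ by local homeomorphisms on a second countable, locally compact, totally disconnected Hausdorff space. Then
\[
\dn C^*(G)\le\binom{k+3}{3}+2k-1 .
\]
In particular this bound holds for $C^*(\Lambda)$, for every $k$-graph $\Lambda$.
\end{thm}

\begin{proof}
Since $C^*(G)$ is the inductive limit of the corners $B=C^*(G|_{X_0})$, it suffices to treat $B$. Put $n_l=m_0+\dots+m_{l-1}$, so that $n_{k+1}=\binom{k+3}{3}+2k$. We prove the following by induction on $l$.
\begin{quote}
For every finite $\F\subseteq B$ and $\ep>0$ there is $N$ such that, if $f:X_0\to[0,1]$ is locally constant, $N$-flat and zero on $P_l(N)$, then $a\mapsto faf$ is $n_l$-coloured within $\ep$ on $\F$.
\end{quote}
For $l=0$ this is trivial, since then $f=0$. For $l=k+1$ we have $P_l(N)=\emptyset$, and the choice $f=1$ gives the theorem.

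Assume the statement for $l$. We may suppose that $\F\subseteq C_c(\Gamma_s)$ for some $s$. Let $N$ be given by the statement for $\F$ and $\ep/3$. By \ref{periodic}(iii) there are $t_0$ and subgroups $H_i$ of rank $l$, with distinct spans, such that $P_l(N)\subseteq\bigcup_iY_{H_i}(t_0)$. Choose $M\ge\max\{s,8N^2\}$ so large that, for every continuous $M$-flat $\zeta:X_0\to[0,1]$,
\begin{equation}\label{split}
\|a-\zeta a\zeta-(1-\zeta^2)^{1/2}a(1-\zeta^2)^{1/2}\|<\ep/3\qquad(a\in\F).
\end{equation}
Apply \ref{extend} to each $H_i$, obtaining $t$, $Y_i=Y_{H_i}(t)$, $\chi^i$, $\chi^i_n$ and $\rho_i$. Let $N_i$ be given by \ref{stratum} for $Y_i$, the set $\{\chi^i\,a|_{Y_i}\,\chi^i:a\in\F\}$ and the tolerance $\ep/4$. Choose $N'\ge\max\{2N,\max_iN_i\}$ so large that a basis of each $H_i$ is realised in $\Gamma_{N'}$ at every point of $Y_{H_i}(t+s)$.

Let $f$ be locally constant, $N'$-flat and zero on $P_{l+1}(N')$. Each set $Z_i=Y_i\cap\supp f$ is then $N'$-aperiodic with respect to $H_i$. For $i\ne i'$ we have $Y_{H_i}(t+s)\cap Y_{H_{i'}}(t+s)\subseteq P_{l+1}(N')$, so no element of $\Gamma_s$ joins $Z_i$ to $Z_{i'}$. By compactness there are clopen sets $W_i'\supseteq Y_i$ such that the sets $W_i=W_i'\cap\supp f$ have the same property. In particular the $W_i$ are disjoint.

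By \ref{stratum}, the map $a\mapsto f\chi^i\,a|_{Y_i}\,\chi^if$ into $C^*(\Gamma|_{Z_i})$ is $m_l$-coloured within $\ep/4$ on $\F$. Compose with $\rho_i$ and lift the order zero maps, using \ref{extend}(ii), (iii). For large $n$ we find that $a\mapsto f\chi^i_na\chi^i_nf$ is $m_l$-coloured within $\ep/3$ on $\F$, as a map into $1_{W_i}B1_{W_i}$. Fix such an $n$ for which also $\supp\chi^i_n\subseteq W_i'$ for all $i$, and put $\zeta=\max_i\chi^i_n$. Then $\zeta$ is $M$-flat, and
\[
f\zeta a\zeta f=\sum_if\chi^i_na\chi^i_nf\qquad(a\in\F).
\]
The corners $1_{W_i}B1_{W_i}$ are orthogonal, so $a\mapsto f\zeta a\zeta f$ is $m_l$-coloured within $\ep/3$ on $\F$.

The function $f'=f(1-\zeta^2)^{1/2}$ vanishes on $P_l(N)$. It is $N$-flat, since $1/N'+(2/M)^{1/2}\le1/N$. So $a\mapsto f'af'$ is $n_l$-coloured within $\ep/3$ on $\F$. Together with (\ref{split}), this proves the statement for $l+1$.
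\end{proof}

\begin{cor}
If $C^*(\Lambda)$ is simple and not elementary, then it is ${\mathcal Z}$-stable, has nuclear dimension at most one, and is either stably finite or purely infinite.
\end{cor}

\begin{proof}
A separable simple non-elementary $C^*$--algebra of finite nuclear dimension is ${\mathcal Z}$-stable \cite{t}, and then has nuclear dimension at most one \cite{ce}. For the dichotomy apply \cite{ror} to a unital corner.
\end{proof}

\begin{rmk}
The dichotomy is also a consequence of the comparison theorem of Liu, Ma and Wu \cite{lmw}. The preprint \cite{o} shows that a separable $C^*$--algebra of finite nuclear dimension with no nonzero elementary subquotient is ${\mathcal Z}$-stable and has nuclear dimension at most one. Granting that result, Theorem \ref{main} gives the same conclusion for every $k$-graph algebra with no such subquotient. We make no use of \cite{o} below.
\end{rmk}

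\section{$k$-graphs with finitely many vertices}

\noindent
In this section $\Lambda^0$ is finite and $A=C^*(\Lambda)$. We begin by describing the ideal which is removed at each stage of the induction.

\begin{lem}\label{ideal}
There is a gauge--invariant ideal $I$ of $A$ such that $A/I$ is zero or is the $C^*$--algebra of a $k$-graph with fewer vertices, $\T^k$ acts transitively on $\Prim I$, and one of the following holds.
\begin{itemize}
\item[(a)] $I$ is $\Oi$-stable.
\item[(b)] There are a $k$-torus $T$ and representations $\rho_\theta$ $(\theta\in T)$ of $A$ on one Hilbert space, pointwise norm continuous in $\theta$, which identify $I$ with $C(T,\K)$. There is a covering homomorphism $\T^k\to T$ such that $\rho_\theta$ is unitarily equivalent to $\rho_1\circ\alpha_z$ whenever $z\mapsto\theta$. The ideal $\rho_1^{-1}(\K)$ is an intersection of ideals, each of which is invariant under some nontrivial subtorus of $\T^k$.
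\end{itemize}
\end{lem}

\begin{proof}
Let $V\subseteq\Lambda^0$ be minimal among nonempty sets such that $r(\lambda)\in V$ implies $s(\lambda)\in V$. Let $I$ be the ideal generated by the $p_v$ with $v\in V$. The claim about $A/I$ follows from \cite[Theorem 5.2]{rsy}. The $C^*$--algebra of the strongly connected $k$-graph $V\Lambda$ is a full corner of $I$, so by \cite[Theorem 3.4]{kp} $I$ has no nontrivial gauge--invariant ideals.

Since $\T^k$ is compact, $K\cdot\Sigma$ is closed in $\Prim I$ whenever $K\subseteq\T^k$ and $\Sigma\subseteq\Prim I$ are closed. So for any $P,P'\in\Prim I$ there is $z$ with $\alpha_z(P')\subseteq P$. If $P\subseteq P'$, this gives $\alpha_z(P)\subseteq P$, and equality follows because $z^{-1}$ is a limit of positive powers of $z$. Hence $P=P'$. Thus points are closed, the action is transitive, and the orbit map is closed. It follows that $\Prim I$ is homeomorphic to a quotient group of $\T^k$.

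Suppose first that $C^*(V\Lambda)$ has no tracial state. Its simple quotients are then purely infinite, by \ref{main} and \cite[Theorem 5.4]{wz2}. So $I$ is a separable continuous field over a finite dimensional space whose fibres are Kirchberg algebras, and (a) holds by \cite[Theorem 4.6]{hrw}.

Suppose instead that there is a tracial state, and let $g(v)$ be its value at $p_v$. Then $g(v)=\sum_{\lambda\in\Lambda^{e_i}(v)}g(s(\lambda))$ for each $i$. By minimality of $V$ the function $g$ is nowhere zero. A vertex at which $g$ is least receives exactly one edge of each degree $e_i$, and $g$ is least at its source too. By minimality again, this holds for every vertex in $V$. So the infinite paths with range in $V$ are finitely many isolated points of $\Lambda^\infty$. They lie in one orbit $O$, whose isotropy group $H$ has finite index in $\Z^k$, and $I=C^*(G|_O)$.

Fix $x_0\in O$. For $x\in O$ choose $n(x)$ with $(x,n(x),x_0)\in G$, from a fixed finite set of coset representatives for $H$. Then $(x,d,y)\mapsto(x,y,d-n(x)+n(y))$ identifies $G|_O$ with $(O\times O)\times H$. Put $T=\widehat H$ and define $\rho_\theta$ on $\ell^2(O)$ by
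\[
\rho_\theta(a)\delta_y=\sum_{(x,d,y)\in G}a(x,d,y)\,\theta(d-n(x)+n(y))\,\delta_x\qquad(a\in C_c(G)).
\]
If $z\in\T^k$ restricts to $\theta$, then the diagonal unitary $(z^{n(x)})_x$ intertwines $\rho_\theta$ and $\rho_1\circ\alpha_z$. This unitary is norm continuous in $z$. So all of (b) holds except perhaps its last sentence.

For a free ultrafilter on $O$, let $\phi$ be the limit of the vector states of $\rho_1$ at the $\delta_x$, and let $J_\phi$ be the kernel of its GNS representation. Take $X_0=\Lambda^\infty$. Let $H'$ be the group of $d$ such that, for some $N$, $(x,d,x)\in\Gamma_N$ for almost all $x$. If $H'$ had rank $k$, then almost all $x$ would lie in one set $Y_{H'}(t)$. But that set is finite, since $\sigma^{tp}x$ is then fixed by some $\sigma^{qp}$ with $q\ge1$ independent of $x$. So $H'$ has rank less than $k$. The state $\phi$ vanishes on homogeneous elements with degree outside $H'$. Hence $J_\phi$ is invariant under the identity component of the annihilator of $H'$, which is a nontrivial subtorus.

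Clearly $\rho_1^{-1}(\K)\subseteq\bigcap_\phi J_\phi$. For the converse, make $O$ into a connected graph of bounded degree by joining $x$ to each $\sigma^{e_i}x$. This graph has property A, as one sees by pushing forward the uniform measure on a large cube in $\N^k$ under the maps $n\mapsto\sigma^nx$. If $a\in\bigcap_\phi J_\phi$, then $\|\rho_1(a)\delta_x\|\to0$ as $x\to\infty$. So $\rho_1(a)$ is a ghost in the uniform Roe algebra of $O$, and is therefore compact \cite[Proposition 11.43]{roe}.
\end{proof}

\begin{lem}\label{torus}
Given $\delta>0$ and finitely many directions in a flat $k$-torus $T$, there is a partition of unity $\lambda_0,\dots,\lambda_k$ on $T$ with the following properties. Each $\lambda_i$ is a finite sum of mutually orthogonal positive continuous functions with supports of diameter less than $\delta$. The function $\lambda_k$ has range $[0,1]$ on every segment of length $\delta$ in one of the given directions.
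\end{lem}

\begin{proof}
Take a linear triangulation of mesh less than $\delta/2$, and perturb its vertices so that no $(k-1)$-simplex is parallel to a given direction. In the barycentric subdivision, let $\beta_i$ be the sum of the coordinate functions at the barycentres of the $i$-simplices. Each of the segments meets the $(k-1)$-skeleton, where $\beta_k=0$, and is not contained in it. By compactness, $\lambda_k=\min\{1,C\beta_k\}$ takes the value $1$ on each of them when $C$ is large. For $i<k$ put $\lambda_i=(1-\lambda_k)\beta_i/(1-\beta_k)$, interpreted as $0$ where $\lambda_k=1$.
\end{proof}

\noindent
Fix a free ultrafilter $\U$ on $\N$, write $A_\U$ for the ultrapower, and put $C=C_0(0,1]\otimes A$. Recall that every ideal of $C$ is the closed span of the elementary tensors which it contains.

\begin{dfn}
A {\bf weight} is a positive contraction $h=(h_n)$ in some $M_m(A_\U)$ which commutes with the diagonal copy of $A$. It defines a homomorphism $\pi_h$ on $C$ by $\pi_h(f\otimes a)=f(h)a$. The weight $h$ is {\bf monochrome} if, for every finite $\F$ and $\ep>0$, the map $a\mapsto h_na$ from $A$ to $A\otimes\K$ is $1$-coloured within $\ep$ on $\F$ for $\U$-almost all $n$. We write $h\sim h'$ if for every finite $\F$ and $\ep>0$ there is a unitary matrix $u$ over $A_\U$ with $\|u(ha\oplus0)u^*-h'a\oplus0\|<\ep$ for $a\in\F$.
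\end{dfn}

\noindent
The relation $\sim$ is an equivalence relation compatible with $\oplus$, and the class of monochrome weights is closed under $\sim$ and $\oplus$. If $hh'=0$ then $h+h'\sim h\oplus h'$, by the rotations whose sines are $(h')^{1/n}$. The next lemma is a version of Voiculescu's homotopy argument \cite{v}.

\begin{lem}\label{absorb}
Let $h,q\in A_\U$ be weights, and put $q_m=\bigoplus_{j=1}^m(j/m)q$. Suppose that for each $m$ there is a contraction $v\in M_{1,m}(A_\U)$ with $v^*\pi_h(\,\cdot\,)v=\pi_{q_m}$. Then $h\oplus q\sim h$.
\end{lem}

\begin{proof}
Expanding $(\pi_h(c)v-v\pi_{q_m}(c))^*(\pi_h(c)v-v\pi_{q_m}(c))$ shows that $\pi_h(c)v=v\pi_{q_m}(c)$, and hence that $v^*v\,\pi_{q_m}(c)=\pi_{q_m}(c)$. So $h$ is the sum of the orthogonal weights $h_0=(1-vv^*)h$ and $vq_mv^*$. The usual unitary dilation of $v$ gives $vq_mv^*\sim q_m$. Thus $h\sim h_0\oplus0\oplus q_m$ and $h\oplus q\sim h_0\oplus q_m\oplus q$. Since $\|0\oplus q_m-q_m\oplus q\|\le1/m$ and $m$ is arbitrary, the result follows.
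\end{proof}

\noindent
To verify the hypothesis of \ref{absorb} we need two known results.
\begin{itemize}
\item[(V)] Let $D$ be a separable $C^*$--algebra of operators on an infinite dimensional Hilbert space, and let $\Psi:D\to M_j$ be c.p.c.\ and zero on $D\cap\K$. Then $\Psi$ is the pointwise limit of compressions $V_i^*(\,\cdot\,)V_i$ by contractions $V_i$ tending weakly to $0$ (Voiculescu; see \cite[\S II.5]{dav}).
\item[(KR)] Let $C$ be separable and nuclear. Let ${\mathcal C}$ be a convex cone of completely positive maps $C\to E$ which is closed under $W\mapsto b^*W(\,\cdot\,)b$ and under $W\mapsto\sum_{i,j}b_i^*W(c_i^*\,\cdot\,c_j)b_j$. A completely positive map $\chi$ lies in the point--norm closure of ${\mathcal C}$ provided that, for each $c\ge0$, $\chi(c)$ lies in the ideal generated by $\{W(d^*cd):W\in{\mathcal C},\,d\in C\}$ \cite[Theorem 4.2]{kr}.
\end{itemize}

\begin{thm}\label{sharp}
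If $\Lambda$ is a $k$-graph with finitely many vertices, then $\dn C^*(\Lambda)\le k$. Equality holds for the $k$-graph $T_k$ of {\rm\cite[Examples 1.7]{kp}}.
\end{thm}

\begin{proof}
The last statement holds because $C^*(T_k)\cong C(\T^k)$. For the first, we prove by induction on $|\Lambda^0|$ that there are monochrome weights $h_0,\dots,h_k\in A_\U$ with sum $1$, such that $h=h_k$ has the following property.
\begin{itemize}
\item[($*$)] Let $J$ be an ideal invariant under a nontrivial subtorus, let $(z_n)$ be a sequence in $\T^k$, and let $0\ne f\in C_0(0,1]$ and $a\in A$. If $\lim_\U\|\alpha_{z_n}(f(h_n))a+J\|=0$, then $a\in J$.
\end{itemize}
It will follow that $a\mapsto a\oplus0$ is a $(k+1)$-coloured map from $A$ to $A\otimes\K$, and so $\dn A\le k$ by (N1).

Take $I$ as in \ref{ideal}. Let $\mu_0,\dots,\mu_k$ be weights for $A/I$ given by the inductive hypothesis (all zero if $A=I$). Lift them to positive elements $\tilde\mu_i\in A_\U$ with sum $1$.

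\medskip\noindent{\em Step 1: the weights.}
Fix continuous functions $b,c,g,g_0:[0,1]\to[0,1]$ as follows:
\begin{itemize}
\item $b=1$ on $[0,\frac14]$ and $b=0$ on $[\frac12,1]$;
\item $c=0$ on $[0,\frac12]$ and $c=1$ on $[\frac34,1]$;
\item $g=1$ on $[\frac18,\frac78]$ and $g(0)=g(1)=0$;
\item $g_0(0)=1$ and $g_0=0$ on $[\frac14,1]$.
\end{itemize}
As $e$ runs through a quasicentral approximate identity for $I$, the formula $a+I\mapsto c(1-e)a$ defines a c.p.c.\ order zero map from $A/I$ to $A_\infty$. By (N2) it carries $1$-coloured approximations to $1$-coloured approximations. For each $n$ we may therefore choose $t_n=1-e$, with $e$ far enough along, so that $t=(t_n)$ commutes with $A$ and the $\tilde\mu_i$, $tI=0$, and each $c(t)\tilde\mu_i$ is a monochrome weight. Note that $1-t\in I_\U$.

Next we choose positive elements $\lambda_0,\dots,\lambda_k\in M(I)_\U$ with sum $1$, such that each $b(t)\lambda_i$ is a monochrome weight commuting with $t$.

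In case (a), there is a unital copy of $\Oi\otimes\Oi$ in $M(I)_\U$ which commutes with the separable subalgebra of $I_\U$ generated by $(1-t)C^*(A,t,\tilde\mu_0,\dots,\tilde\mu_k)$. Let $y$ be a positive element of the first factor with spectrum $[0,1]$. Put $\lambda_k=y$, $\lambda_0=1-y$, and $\lambda_i=0$ otherwise. The weights $b(t)\lambda_i$ are monochrome by (N3), applied to the nuclear algebra $C^*(b(t)A)$.

In case (b), let $\lambda_{i,n}\in C(T)$ be given by \ref{torus} for the first $n$ rational directions and a number $\delta_n\le1/n$. We take $\delta_n$ so small that $b(t_n)^{1/2}a\,b(t_n)^{1/2}\in C(T,\K)$ varies by at most $1/n$ on sets of diameter $\delta_n$, for $a$ among the first $n$ terms of a dense sequence in $A$. Evaluation at one point of each small support, followed by compression to a matrix algebra, shows that $b(t)\lambda_i$ is monochrome.

In both cases put
\[
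h_i=b(t)\lambda_i+c(t)\tilde\mu_i\quad(i<k),\qquad h'=b(t)\lambda_k+c(t)\tilde\mu_k,\qquad h=h'+1-b(t)-c(t).
\]
The weights $h_0,\dots,h_{k-1}$ and $h'$ are orthogonal sums of monochrome weights, so they are monochrome. Also $h_0+\dots+h_{k-1}+h=1$. It remains to show that $h$ satisfies ($*$) and that $h\sim h'$.

\medskip\noindent{\em Step 2: property $(*)$.}
Let $J$, $(z_n)$, $f$ and $a$ be as in ($*$), and let $z=\lim_\U z_n$. Modulo $I_\U$ we have $h=\mu_k$, so $a\in I+J$ by the inductive hypothesis. We may therefore assume $a\in I$. Put $a'=\alpha_z^{-1}(a)$. Since $ta'=0$, the hypothesis says that $f(\lambda_k)a'$ vanishes in $\prod_\U I/\alpha_{z_n}^{-1}(I\cap J)$.

In case (a), the element $f(y)$ is full in a unital copy of $\Oi$ which commutes with $a'$. So $a'$ vanishes in this ultraproduct, and $a\in J$. In case (b), $I\cap J$ corresponds to a closed subset of $T$ which is invariant under a nontrivial subtorus. If $a\notin J$, then $\|\rho_\theta(a)\|$ is bounded below on a segment in this subset with rational direction. For large $n$, the function $\lambda_{k,n}$ has range $[0,1]$ on every translate of that segment. This contradicts the hypothesis.

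\medskip\noindent{\em Step 3: the rotation.}
Put $q=g(t)h$ and $q'=g(t)h'$. Regard $C^*(1,t,h,h')$ as a $C[0,1]$-algebra by means of the central element $t$. Over $[0,\frac14]\cup[\frac34,1]$ we have $h=h'$ and $q=q'$. Over $[\frac18,\frac78]$ we have $q=h$ and $q'=h'$. Let $u:[0,1]\to M_2$ be a continuous path of unitaries which is the identity on $[0,\frac18]\cup[\frac78,1]$ and the flip on $[\frac14,\frac34]$. On the two remaining intervals all four elements agree. Hence
\[
u(t)(h\oplus q')u(t)^*=h'\oplus q .
\]
As $u(t)$ commutes with $A$, we get $h\oplus q'\sim h'\oplus q$. So it suffices to prove that $h\oplus q'\sim h$ and $h'\oplus q\sim h'$.

We use \ref{absorb}. Let $\pi$ be $\pi_h$ or $\pi_{h'}$, and let $\chi:C\to M_m(I_\U)$ be $\pi_{q_m}$ or $\pi_{q'_m}$. We need a contraction $v$ with $v^*\pi(\,\cdot\,)v=\chi$. It is enough to approximate $\chi$ pointwise by maps $v^*\pi(\,\cdot\,)v$. Indeed, multiplying $v$ on the left by the image of an approximate identity of $C$ makes it nearly contractive, and a diagonal argument then gives equality.

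\medskip\noindent{\em Step 4: domination in case {\rm(a)}.}
Let ${\mathcal C}$ consist of the maps $v^*\pi(\,\cdot\,)v$ with $v\in g_0(t)M_{1,m}(I_\U)$. We have $g_0(t)\pi(f\otimes a)=f(y)g_0(t)a$, and this commutes with the second copy of $\Oi$. Using two isometries with orthogonal ranges from that copy, we see that ${\mathcal C}$ is closed under sums. It is clearly closed under the two operations in (KR).

We claim that, for $a\in A_+$, the element $g(t)a$ lies in the ideal of $I_\U$ generated by $g_0(t)a$. For $P\in\Prim I$, let $\|a\|_P$ be the norm of $a$ in an irreducible representation of $I$ with kernel $P$. This is continuous along the gauge action, which is transitive on $\Prim I$. Let $\ep>0$ and put $a_n=g_0(t_n)^{1/2}a\,g_0(t_n)^{1/2}$. By compactness of $\T^k$, and because $g_0(t)$ acts as the identity on $I$, for almost all $n$ we have $\|a_n+P\|>\|a\|_P-\ep$ for all $P$. Then $g(t_n)^{1/2}(a-3\ep)_+g(t_n)^{1/2}$ lies in the ideal generated by $(a_n-\ep)_+$. As $I$ is purely infinite, it is a limit of elements $w^*a_nw$ with $\|w\|^2\le2\|a\|/\ep$. This proves the claim.

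Now let $c_0\in C_+$, and let $J$ be the ideal of $I_\U$ generated by $g_0(t)\pi(Cc_0C)$. The elements $c'\in C$ with $g_0(t)\pi(c')\in J$ form an ideal containing $c_0$. Suppose $f\otimes a$ is a nonzero positive elementary tensor in this ideal. Since $\Oi$ is simple, $g_0(t)a\in J$. By the claim $g(t)a\in J$, and so $\chi(f\otimes a)\in M_m(J)$. Hence $\chi(c_0)\in M_m(J)$, and (KR) gives the required approximation.

\medskip\noindent{\em Step 5: domination in case {\rm(b)}.}
If the Hilbert space in (b) is finite dimensional, then $I$ is unital, so $g(t)=0$ and $\chi=0$. Assume that it is not, and let ${\mathcal Q}$ be its Calkin algebra. By the Choi--Effros theorem, choose c.p.c.\ lifts $\pi_n:C\to A$ and $\chi_n:C\to M_m(I)$. Fix a finite self-adjoint set $\F\subseteq C$ and $\ep>0$. Call $(n,\theta)$ {\em good} if there is a c.p.c.\ map $\Psi:{\mathcal Q}\to M_m(\K)$ with
\[
\|\Psi(\rho_\theta\pi_n(c')+\K)-\chi_n(c')(\theta)\|<\ep\qquad(c'\in\F).
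\]

We claim that, for almost all $n$, $(n,\theta)$ is good for every $\theta$. If not, choose $\theta_n$ such that $(n,\theta_n)$ is not good for almost all $n$. Choose $z_n\mapsto\theta_n$, and let $\theta=\lim_\U\theta_n$. Consider the homomorphisms
\[
\Pi=(\rho_{\theta_n}\pi_n+\K)_n:C\to{\mathcal Q}_\U,\qquad \chi'=(\chi_n(\,\cdot\,)(\theta_n))_n:C\to M_m(\K)_\U .
\]
Suppose that $\Pi(f\otimes a)=0$ with $f\ne0$. Apply property ($*$) of $\mu_k$ to each of the ideals in the last sentence of \ref{ideal}(b); they all contain $I$. We find that $\rho_\theta(a)$ is compact. Since $\rho_{\theta_n}(a)\to\rho_\theta(a)$ in norm and $g(t)I=0$, it follows that $\chi'(f\otimes a)=0$. Hence $\chi'$ factors through the nuclear algebra $\Pi(C)$.

Approximate the induced map on $\Pi(C)$ by a composite of c.p.c.\ maps through a matrix algebra $M_j$. The map out of $M_j$ lifts to a sequence of c.p.c.\ maps $M_j\to M_m(\K)$. For the map into $M_j$, represent ${\mathcal Q}$ faithfully with infinite multiplicity, and let ${\mathcal Q}_\U$ act on the ultrapower of the Hilbert space. By (V), the map is approximately a compression, and so it is approximately the ultraproduct of a sequence of c.p.c.\ maps ${\mathcal Q}\to M_j$. Thus $(n,\theta_n)$ is good for almost all $n$. This contradiction proves the claim.

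Fix $n$ such that $(n,\theta)$ is good for every $\theta$. Cover $T$ by finitely many open sets $U_i$, on each of which $\rho_\theta\pi_n(c')$ and $\chi_n(c')(\theta)$ vary by less than $\ep$ for $c'\in\F$. Choose a point of each $U_i$, and compress the corresponding $\Psi$ to a large matrix algebra. By (V) there are contractions $V_i\in M_{1,m}(\K)$ with
\[
\|V_i^*\rho_\theta\pi_n(c')V_i-\chi_n(c')(\theta)\|<4\ep\qquad(\theta\in U_i,\ c'\in\F).
\]
Choose the $V_i$ in turn, each far along a weakly null sequence. Then $V_i^*V_{i'}$ and $V_i^*\rho_\theta\pi_n(c')V_{i'}$ are as small as we like for $i\ne i'$, uniformly in $\theta\in T$ and $c'\in\F$. Let $(\phi_i)$ be a partition of unity subordinate to $(U_i)$, and put $v_n=\sum_i\phi_i^{1/2}V_i\in M_{1,m}(I)$. We may arrange that $\|v_n\|\le2$ and $\|v_n^*\pi_n(c')v_n-\chi_n(c')\|<5\ep$ for $c'\in\F$. Then $v=(v_n)$ gives the required approximation, and the induction is complete.
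\end{proof}

\begin{cor}\label{graphs}
For every directed graph $E$ we have $\dn C^*(E)\le1$.
\end{cor}

\begin{proof}
Every graph algebra is an inductive limit of $C^*$--algebras of finite graphs \cite[\S1]{rs} (see also \cite{efs}). So by (N1) we may assume that $E$ is finite. Attach a loop to each vertex of $E$ at which no Cuntz--Krieger sum relation is imposed. The resulting graph gives a $1$-graph with finitely many vertices and no sources. Its $C^*$--algebra maps onto $C^*(E)$, by sending the generator of each new loop to the corresponding vertex projection. Now apply \ref{sharp} and (N1).
\end{proof}

\end{document}
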